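\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\PL}{\mathrm{PL}(\mathcal T_h)}

\title{An optimal boundary Harnack inequality and weighted finite elements\\ for the fractional Laplacian in arbitrary open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Weighted finite elements for the Dirichlet problem for $(-\Delta)^s$, $s\in(0,1)$, approximate the quotient of the solution $u$ by a fixed weight. When the weight is a power of the distance to the boundary, their theory needs a smooth domain. We take as weight the solution $w$ with right-hand side $1$, and prove that in \emph{every} bounded open set
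\[
\Big|u(x)-\frac{u(z)}{w(z)}\,w(x)\Big|\le C|x-z|,\qquad x,z\in\Omega,
\]
for regular data, with a constant that depends on the set only through its diameter. The exponent $1$ is optimal. The proof rests on a Friedland--Hayman inequality for the Caffarelli--Silvestre weight, which we establish for all $s\in(0,1)$. As a consequence, on quasi-uniform meshes that ignore the boundary, the basis $w\times(\text{piecewise linear functions})$ converges in $H^s$ with order $h^{1-s}$ in every bounded open set, $h^{3/2-s}$ in every Lipschitz domain, and $h^{2-s}\lvert\log h\rvert^{1/2}$ in every Lipschitz polytope. In polytopes the $L^2$-error is of order $h^2\lvert\log h\rvert^{1/2}$.
\end{abstract}

{\small\textbf{\textit{AMS Subject Classification --- }}35R11; 35B65; 65N30; 65N15.}

\tableofcontents

\section{Introduction and main results}

This paper concerns the boundary behaviour and the finite element approximation of the solution of
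\begin{equation}\label{eq:problem}
(-\Delta)^s u=f\quad\text{in }\Omega,\qquad u=0\quad\text{in }\R^d\setminus\Omega,
\end{equation}
where $s\in(0,1)$, $d\ge1$, and $\Omega\subset\R^d$ is a bounded open set on which no regularity is imposed. Here
\[
(-\Delta)^su(x)=C_{d,s}\,\mathrm{P.V.}\int_{\R^d}\frac{u(x)-u(x')}{|x-x'|^{d+2s}}\dd x'
\]
is the operator with symbol $|\xi|^{2s}$.

Since $u$ is singular at $\partial\Omega$, piecewise linear elements on quasi-uniform meshes converge only with order about $h^{1/2}$ in the energy norm \cite{AB,BN1}. Del Teso, Fronzoni and G\'omez-Castro \cite{TFG} multiply the basis by $\delta^s$, where $\delta$ is a regularized distance to the boundary. They reach the order $h^{2-s}\lvert\log h\rvert^{1/2}$ when $\partial\Omega$ is slightly better than $C^3$. Their analysis relies on the smoothness of $u/\delta^s$, and they point out that rougher domains call for a better regularity theory of the quotient. With that weight no such theory is possible even in polygons, because at a corner $u$ vanishes at a rate that depends on the angle \cite{BB}.

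We develop this theory with a different weight, the \emph{torsion function} $w$, which solves \eqref{eq:problem} with $f=1$. In a ball $B_R(0)$ it is a multiple of $(R^2-|x|^2)_+^s$, one of the weights proposed in \cite{TFG}. In a general open set, $u$ and $w$ need not even be continuous up to the boundary. Our main result is that, nevertheless, $u$ differs from a multiple of $w$ by $O(|x-z|)$ around every point $z\in\Omega$, uniformly in $z$ and in $\Omega$.

The exponent $1$ is exactly what the finite element method needs. An error of size $h$ on the elements close to a set of codimension $\beta$ contributes $h^{1-s+\beta/2}$ to the energy norm. Corners and edges have codimension at least $2$, so they do not lower the order $2-s$, whatever their angles.

\subsection{Preliminaries and functional setting}

After a dilation we assume $\operatorname{diam}\Omega\le1$. We write $d_\Omega(x)=\dist(x,\R^d\setminus\Omega)$.

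\paragraph{Sobolev and H\"older spaces.}
Let
\[
a(u,v)=\frac{C_{d,s}}2\iint_{\R^d\times\R^d}\frac{(u(x)-u(x'))(v(x)-v(x'))}{|x-x'|^{d+2s}}\dd x\dd x',\qquad [v]=a(v,v)^{1/2}.
\]
The energy space $V$ is the closure of $C_c^\infty(\Omega)$ in $H^s(\R^d)$, with norm $[\,\cdot\,]$. If $\Omega$ is Lipschitz, it consists of the functions of $H^s(\R^d)$ that vanish a.e.\ outside $\Omega$. In general they vanish there quasi-everywhere, and this characterizes $V$ \cite[Chapter 10]{AH}. Hence $V$ is stable under multiplication by Lipschitz functions, and
\begin{equation}\label{eq:ideal}
v\in H^s(\R^d),\quad |v|\le|v'|\ \text{ with }v'\in V\qquad\Longrightarrow\qquad v\in V .
\end{equation}
For $\alpha\in(0,1]$, $W^{\alpha,\infty}$ is the space of bounded $\alpha$-H\"older functions, and $W^{0,\infty}=L^\infty$.

\paragraph{Weak formulation and the torsion function.}
The solution of \eqref{eq:problem} is the function $u\in V$ with $a(u,v)=\int fv$ for all $v\in V$. The comparison principle gives $0<w\le C(d,s)$ in $\Omega$ and $|u|\le\|f\|_{L^\infty}w$. For bounded $f$, the function $u$ is continuous in $\Omega$.

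\paragraph{Regularity of the domain.}
Our regularity results use no assumption on $\Omega$. To state the convergence rates, we measure the size of the set where $\partial\Omega$ is not smooth. For $\beta\in[0,2]$, we say that $\Omega$ satisfies $(\mathrm A_\beta)$ if there are $\Lambda\ge1$ and a closed set $\Sigma\subset\partial\Omega$ such that, with $\rho(x)=\min\{1,\dist(x,\Sigma)\}$:
\begin{itemize}
\item[(i)] $|\{x\in B_R(z):\rho(x)<r\}|\le\Lambda R^d(r/R)^\beta$ for all $z\in\R^d$ and $0<r\le R\le1$;
\item[(ii)] for each $z\in\partial\Omega\setminus\Sigma$, a similarity maps $B_{\rho(z)/\Lambda}(z)$ onto $B_1(0)$ and its intersection with $\Omega$ onto $\{x\in B_1(0):x_d>\psi(x_1,\dots,x_{d-1})\}$, where $\psi(0)=0$, $\nabla\psi(0)=0$ and $\|\psi\|_{C^4}\le\Lambda$.
\end{itemize}
Taking $\Sigma=\partial\Omega$, every open set satisfies $(\mathrm A_0)$ with $\Lambda=\Lambda(d)$, every Lipschitz domain satisfies $(\mathrm A_1)$, and the Koch snowflake satisfies $(\mathrm A_\beta)$ with $\beta=2-\log4/\log3$. Lipschitz polytopes satisfy $(\mathrm A_2)$, with $\Sigma$ the union of the faces of dimension at most $d-2$. So do their images under smooth diffeomorphisms, and smooth domains with $\Sigma=\emptyset$.

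\paragraph{Over-triangulations.}
Let $0<h\le1/2$. Take a conforming triangulation of $\R^d$ whose simplices have diameter at most $h$ and contain a ball of radius $h/\sigma$, for a fixed $\sigma$. Let $\mathcal T_h$ consist of those simplices that meet $\Omega$. We denote their vertices by $x_i$, the corresponding hat functions on $\R^d$ by $\varphi_i$, and the span of the $\varphi_i$ by $\PL$.

\paragraph{Weighted elements.}
We set $V_h=w\,\PL\subset V$. This space has dimension $O(h^{-d})$. The discrete problem is:
\begin{equation}\label{eq:WFEM}
\text{Find }u_h\in V_h\text{ such that }a(u_h,v)=\int_\Omega fv\dd x\quad\text{for all }v\in V_h .
\end{equation}
The weight depends neither on $f$ nor on $h$. It is not explicit, and we discuss its computation in Section \ref{sec:open}.

\subsection{Main results}

\subsubsection{Regularity of the quotient in arbitrary open sets}

\begin{theorem}\label{thm:quotient}
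Let $s\in(0,1)$ and let $\Omega$ be any open set with $\operatorname{diam}\Omega\le1$. Let $\alpha\in[0,1]$ with $\alpha>1-2s$, and let $f\in W^{\alpha,\infty}(\R^d)$. Then
\begin{equation}\label{eq:main}
\Big|u(x)-\frac{u(z)}{w(z)}\,w(x)\Big|\le C\,|x-z|\,\|f\|_{W^{\alpha,\infty}}\qquad\text{for all }x,z\in\Omega,
\end{equation}
where $C$ depends only on $d$, $s$ and $\alpha$. In particular, $w\,|\nabla(u/w)|\le C\|f\|_{W^{\alpha,\infty}}$ in $\Omega$. If $s<1/2$, then also $\|u/w\|_{C^{0,1-2s}(\Omega)}\le C\|f\|_{W^{\alpha,\infty}}$.
\end{theorem}

The local counterpart of this result is a boundary Harnack inequality.

\begin{theorem}\label{thm:BHI}
Let $s\in(0,1)$, let $\Omega$ be any open set as above, $z\in\Omega$ and $R>0$. Let $u_1,u_2\in H^s(\R^d)$ be weakly $s$-harmonic in $\Omega\cap B_{2R}(z)$ and vanish in $B_{2R}(z)\setminus\Omega$, in the sense that $\eta u_1,\eta u_2\in V$ for all $\eta\in C_c^\infty(B_{2R}(z))$. Assume $u_2\ge0$ and $u_2\not\equiv0$. Then
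\[
\Big|u_1(x)-\frac{u_1(z)}{u_2(z)}\,u_2(x)\Big|\le C(d,s)\,\frac{|x-z|}{R}\,\|u_1\|_{L^\infty(\R^d)}\qquad\text{for all }x\in\Omega\cap B_{R/8}(z).
\]
\end{theorem}

The exponent $1$ cannot be improved in the interior. Section \ref{sec:example} shows that it can also be attained at the boundary.

\subsubsection{Convergence rates in \texorpdfstring{$H^s$ and $L^2$}{Hs and L2}}

Given $\beta\in[0,2]$, let $t_*=1-2s+\beta/2$. Let $L_h=\lvert\log h\rvert^{1/2}$ if $\beta=2$, and $L_h=1$ otherwise. Define
\[
\varepsilon_t(h)=\begin{cases}h^{t+s}&\text{if }t<t_*,\\ h^{1-s+\beta/2}\,L_h\,\lvert\log h\rvert&\text{if }t=t_*,\\ h^{1-s+\beta/2}\,L_h&\text{if }t>t_*.\end{cases}
\]

\begin{theorem}\label{thm:rates}
Let $s\in(0,1)$ and let $\Omega$ satisfy $(\mathrm A_\beta)$. Let $t\in[0,2]$ and $f\in H^t(\R^d)$. Then the solution $u_h$ of \eqref{eq:WFEM} satisfies
\[
[u-u_h]\le C\,\varepsilon_t(h)\,\|f\|_{H^t},\qquad \|u-u_h\|_{L^2}\le C\,\varepsilon_0(h)\,\varepsilon_t(h)\,\|f\|_{H^t},
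\]
where $C$ depends only on $d,s,t,\beta,\Lambda$ and $\sigma$.
\end{theorem}

For $t<t_*$, no space of dimension $O(h^{-d})$ gives a better order in the energy norm. Indeed, the solutions include all functions of $H^{t+2s}(\R^d)$ supported in a fixed ball of $\Omega$, and $h^{t+s}$ is the order of the corresponding Kolmogorov width. The cases $\beta=0,1,2$ read as follows.

\begin{corollary}\label{cor:rates}
Let $s\in(0,1)$.
\begin{itemize}
\item[(a)] In every open set with $\operatorname{diam}\Omega\le1$, $[u-u_h]\le Ch^{1-s}\|f\|_{H^1}$. If $s<1/2$, also $[u-u_h]\le Ch^s\|f\|_{L^2}$. The constants do not depend on $\Omega$.
\item[(b)] In every Lipschitz domain, $[u-u_h]\le Ch^{3/2-s}\|f\|_{H^{3/2}}$.
\item[(c)] In every Lipschitz polytope, $[u-u_h]\le Ch^s\|f\|_{L^2}$ and
\[
\|u-u_h\|_{L^2}+h^s[u-u_h]\le Ch^2\lvert\log h\rvert^{1/2}\|f\|_{H^2}.
\]
\end{itemize}
\end{corollary}

\subsection{Comments on related literature}

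The smoothness of $u/\delta^s$ in smooth domains is due to Ros-Oton and Serra \cite{RS14}, Grubb \cite{Gr}, and Abatangelo and Ros-Oton \cite{AR}. In Lipschitz domains, Bogdan \cite{Bo} proved that quotients of positive $s$-harmonic functions are H\"older continuous with a small exponent; see \cite{RS19} for more general operators. Bogdan, Kulczycki and Kwa\'snicki \cite{BKK} proved that in arbitrary open sets these quotients are bounded and have boundary limits. H\"older estimates for quotients in slit domains appear in \cite{ACS,CSS,DS}. For $u$ itself, the Sobolev regularity in Lipschitz domains stops at $s+1/2$; see \cite{BN1} and the recent papers \cite{CFR,MY}. We do not know of an earlier estimate with a sharp exponent that is valid in all open sets, or in all Lipschitz domains.

Our proof combines the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF} with a Harnack inequality. This is how Lipschitz bounds are obtained in two-phase free boundary problems \cite{CSa}. The formula depends on the inequality of Friedland and Hayman \cite{FH}, which we need for the weight $y^{1-2s}$. Its usual proof uses symmetrization and the isoperimetric inequality. That route is problematic for $s>1/2$, where the weight is not log-concave. We use the Gaussian formulation of Beckner, Kenig and Pipher (see \cite[Chapter 12]{CSa}), but replace symmetrization by a short spectral argument, Lemma \ref{lem:FH}. This is the main new ingredient. A monotonicity formula for the same weight, with a non-explicit exponent, was proved in \cite{TVZ} for pairs whose traces have disjoint supports.

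On the numerical side, shape-regular graded meshes give the order $n^{-1/(2(d-1))}$, up to logarithms, with $n$ piecewise linear unknowns in dimension $d\ge2$ \cite{AB,BN2}. Corollary \ref{cor:rates}(c) gives $n^{-(2-s)/d}$, up to a logarithm, without grading. For analytic data, $hp$-elements on anisotropic geometric meshes converge exponentially in polygons and cuboids \cite{FMMS,BFMMS}. The weighted method of \cite{TFG}, whose quadrature is studied in \cite{TFG2}, requires at least a $C^{1,1}$ boundary. In that setting, \cite{TFG} asks for the rate $h^s$ with $L^2$ data and the rate $h^2$ in $L^2$. Corollary \ref{cor:rates}(c) gives these two rates in polytopes for our weight, the second up to a logarithm. For second-order equations, weighted bases go back to Kantorovich; see \cite{HRW}.

\section{Proofs of the main results}

We first lift the problem to $\R^{d+1}_+=\{X=(x,y):y>0\}$. Let $\B_r(z)$ be the ball of $\R^{d+1}$ with centre $(z,0)$ and radius $r$, and let $\B_r^+(z)$ be its upper half. We write $G(x)$ for the trace $G(x,0)$ of a function $G$. Let
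\[
\E v(\cdot,y)=P_y*v,\qquad P_y(x)=p_{d,s}\,\frac{y^{2s}}{(|x|^2+y^2)^{(d+2s)/2}},\qquad\int_{\R^d}P_y=1,
\]
be the extension of Caffarelli and Silvestre \cite{CS}. There is $c_s>0$ such that, with $\mathrm d\mu=c_sy^{1-2s}\dd X$,
\begin{equation}\label{eq:CS}
\int\nabla\E v\cdot\nabla\Phi\dd\mu=a(v,\Phi(\cdot,0)),\qquad[\Phi(\cdot,0)]^2\le\int|\nabla\Phi|^2\dd\mu
\end{equation}
for all $v\in H^s(\R^d)$ and all $\Phi\in H^1(\R^{d+1}_+,\mu)$ with bounded support. Put
\[
N=d+2-2s,\qquad\|G\|_{z,R}=R^{-1-N/2}\,\|G\|_{L^2(\B_R^+(z),\mu)} .
\]
Since $\mu(\B_R^+(z))=cR^N$, this norm scales like a gradient.

A \emph{test function} for $\B_R^+(z)$ is a function $\Phi\in H^1(\R^{d+1}_+,\mu)$ that vanishes outside $\B_R^+(z)$ and has its trace in $V$. We call $G\in H^1(\B_R^+(z),\mu)$ a \emph{solution} in $\B_R^+(z)$ if $\eta G$ is a test function for all $\eta\in C_c^\infty(\B_R(z))$, and $\int\nabla G\cdot\nabla\Phi\dd\mu=0$ for all test functions $\Phi$. Testing with $\eta^2G$ gives
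\begin{equation}\label{eq:cacc}
\int|\nabla(\eta G)|^2\dd\mu=\int G^2|\nabla\eta|^2\dd\mu
\end{equation}
for Lipschitz $\eta$ with compact support in $\B_R(z)$.

We use two consequences of the theory of equations with $A_2$ weights; see \cite{FKS} and \cite[Chapters 3 and 6]{HKM}. First, test with $\eta\min\{G^\pm/\epsilon,1\}$, $\eta\ge0$, and let $\epsilon\to0$. This shows that the even reflections of $G^\pm$ are subsolutions of $\operatorname{div}(|y|^{1-2s}\nabla\,\cdot\,)=0$ in the whole ball. Hence
\begin{equation}\label{eq:locbdd}
\sup_{\B_{r/2}^+(z)}G^\pm\le C(d,s,p)\Big(r^{-N}\int_{\B_r^+(z)}(G^\pm)^p\dd\mu\Big)^{1/p}\qquad\text{for }r\le R,\ p>0 .
\end{equation}
Second, if $B_r(z)\subset\Omega$, the even reflection of $G$ solves that equation in $\B_r(z)$. It is then continuous there, and it satisfies Harnack's inequality if it is nonnegative. None of the constants depends on $\Omega$.

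\subsection{A weighted Friedland--Hayman inequality}

Let $\nu$ be the probability measure on $\R^{d+1}_+$ proportional to $y^{1-2s}e^{-|X|^2/2}\dd X$.

\begin{lemma}\label{lem:FH}
Let $s\in(0,1)$. If $F_+,F_-\in H^1(\R^{d+1}_+,\nu)$ are nonnegative, $F_+F_-=0$ and $\int F_\pm^2\dd\nu=1$, then
\[
\int|\nabla F_+|^2\dd\nu+\int|\nabla F_-|^2\dd\nu\ge2 .
\]
\end{lemma}

\begin{proof}
All norms are those of $L^2(\nu)$. Let $F=F_+-F_-$, so that $\|F\|^2=2$ and the left-hand side equals $\|\nabla F\|^2$. Set
\[
c=\int F\dd\nu\in\R,\qquad b=\int xF\dd\nu\in\R^d,\qquad D=2c^2+|b|^2 .
\]

The products $Q=\mathrm{He}_{\mathbf k}(x)L_j^{(-s)}(y^2/2)$ of Hermite and Laguerre polynomials form an orthogonal basis of $L^2(\nu)$. They satisfy
\[
\int\nabla Q\cdot\nabla G\dd\nu=(|\mathbf k|+2j)\int QG\dd\nu\qquad\text{for all }G\in H^1(\R^{d+1}_+,\nu).
\]
The eigenvalue $0$ corresponds to the constants, the eigenvalue $1$ to the orthonormal functions $x_1,\dots,x_d$, and all other eigenvalues are at least $2$. By Bessel's inequality for $\nabla F$,
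\begin{equation}\label{eq:bessel}
\|\nabla F\|^2\ge|b|^2+2\big(\|F\|^2-c^2-|b|^2\big)=4-D .
\end{equation}

It remains to show that $D\le2$. Let $\psi=2c+b\cdot x$. We claim that
\begin{equation}\label{eq:prekopa}
2\,\|\psi^+\|\,\|\psi^-\|\le|b|^2 .
\end{equation}
This is clear if $b=0$. Otherwise $\psi=|b|(\tau+\xi)$, where $\tau\in\R$ and $\xi$ is a standard normal variable under $\nu$. The function $m(\tau)=\int((\tau+\xi)^+)^2\dd\nu$ is the convolution of two log-concave functions on $\R$, so it is log-concave \cite{Pr}. Therefore
\[
\|\psi^+\|^2\|\psi^-\|^2=|b|^4m(\tau)m(-\tau)\le|b|^4m(0)^2=|b|^4/4,
\]
which is \eqref{eq:prekopa}. Now
\[
D=\int F\psi\dd\nu\le\int(F_+\psi^++F_-\psi^-)\dd\nu\le\|\psi^+\|+\|\psi^-\| .
\]
Squaring and using \eqref{eq:prekopa}, we get $D^2\le\|\psi\|^2+|b|^2=4c^2+2|b|^2=2D$. Hence $D\le2$, and \eqref{eq:bessel} concludes the proof.
\end{proof}

The monotonicity formula now follows as in \cite{ACF}. We state it in the form that we need.

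\begin{lemma}\label{lem:ACF}
If $G$ is a solution in $\B_R^+(z)$, then for $0<r\le R$
\[
\|G^+\|_{z,r}\,\|G^-\|_{z,r}\le C(d,s)\,\|G^+\|_{z,R}\,\|G^-\|_{z,R}.
\]
\end{lemma}

\begin{proof}
We may take $z=0$, $R=1$ and $r\le1/4$. We only use that $F=G^\pm$ satisfies
\begin{equation}\label{eq:identity}
\int\nabla F\cdot\nabla(\eta F)\dd\mu=0\qquad\text{for Lipschitz $\eta$ with compact support in }\B_1(0).
\end{equation}
This identity persists if we add a variable on which $G$ does not depend. The conclusion in the higher dimension implies the original one, after doubling $r$. So we may assume $d\ge2$, and then $N>2$.

Write $\mathrm d\mu=r^{N-1}\dd r\dd\omega$, with $\omega$ a measure on the upper unit half-sphere. Set
\[
H(r)=\int F(r\theta)^2\dd\omega(\theta),\qquad A(r)=\int_{\B_r^+}|\nabla F|^2\dd\mu,\qquad I(r)=rH'(r)+(N-2)H(r).
\]
Taking $\eta$ radial in \eqref{eq:identity} gives $r^{N-1}H'=2A$. Thus $H$ is $C^1$ and nondecreasing, $I=2r^{2-N}A+(N-2)H$ is locally absolutely continuous, and
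\[
I'(r)=2r^{2-N}A'(r)=2r\int|\nabla F|^2(r\theta)\dd\omega .
\]
For a.e.\ $r$ with $H(r)>0$, the function $\phi=F(r\,\cdot)$ belongs to $H^1(\omega)$. Define $\gamma\ge0$ by
\[
\gamma(\gamma+N-2)\int\phi^2\dd\omega=\int|\nabla_\theta\phi|^2\dd\omega .
\]
Since $r^2F_r^2+\gamma^2F^2\ge2\gamma rFF_r$, we obtain
\[
\tfrac12rI'=\int r^2F_r^2\dd\omega+\gamma(\gamma+N-2)H\ge\gamma rH'+\gamma(N-2)H=\gamma I .
\]
On the other hand, $\widetilde F(X)=|X|^\gamma\phi(X/|X|)$ satisfies
\[
\frac{\int|\nabla\widetilde F|^2\dd\nu}{\int\widetilde F^2\dd\nu}=\gamma(2\gamma+N-2)\,\frac{\int_0^\infty\varrho^{2\gamma+N-3}e^{-\varrho^2/2}\dd\varrho}{\int_0^\infty\varrho^{2\gamma+N-1}e^{-\varrho^2/2}\dd\varrho}=\gamma .
\]
Denote by a subscript $\pm$ the quantities associated with $G^\pm$. Lemma \ref{lem:FH} gives $\gamma_++\gamma_-\ge2$, and so $r(I_+I_-)'\ge4I_+I_-$. This also holds where one of $H_\pm$ vanishes, since the corresponding $I_\pm$ vanishes there and both $I_\pm$ are nondecreasing. Hence $r^{-4}I_+I_-$ is nondecreasing.

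Finally, the monotonicity of $H$ gives $\|F\|_{0,r}^2\le Cr^{-2}H(r)\le Cr^{-2}I(r)$. Together with the Caccioppoli inequality that follows from \eqref{eq:identity}, it also gives $I(1/2)\le C\|F\|_{0,1}^2$.
\end{proof}

\subsection{Proof of the boundary Harnack inequality}

Lemma \ref{lem:ACF} controls a product. To control each factor, we show that the two parts of a solution vanishing at a point of $\Omega$ have comparable size. No condition on $\Omega$ is needed, because Harnack chains can pass through the upper half-space. The barrier below is the one used in \cite{ACS,CSS}, and the proof of (a) follows an idea found in \cite{DS}.

\begin{lemma}\label{lem:balance}
Let $G$ be a solution in $\B_{4r}^+(z)$ with $G\ge-M$, where $M\ge0$. Then, with $C=C(d,s)$:
\begin{itemize}
\item[(a)] $G\le C\,(G(z,r)+M)$ in $\B_r^+(z)$;
\item[(b)] if $z\in\Omega$ and $G(z)=0$, then $G\le CM$ in $\B_r^+(z)$.
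\end{itemize}
\end{lemma}

\begin{proof}
Take $z=0$ and $r=1$, and let $m=G(0,1)+M\ge0$. The nonnegative function $G+M$ solves $\operatorname{div}(y^{1-2s}\nabla\,\cdot\,)=0$ for $y>0$. Harnack's inequality along chains of Whitney balls gives $K=K(d,s)>0$ such that
\begin{equation}\label{eq:chain}
C^{-1}y^K\,m\le G+M\le Cy^{-K}\,m\qquad\text{in }\B_3^+(0).
\end{equation}
For $p=(1-s)/K$ the function $y^{-Kp}$ is locally $\mu$-integrable. So (a) follows from \eqref{eq:locbdd}.

For (b) it suffices to prove that $m\le CM$. Let $y_0=\sqrt{(1-s)/d}$ and $x_0\in B_1(0)$. Consider
\[
\mathcal C=B_1(x_0)\times(0,y_0)\subset\B_3^+(0),\qquad Q=|x-x_0|^2-\frac d{2-2s}\,y^2 .
\]
We have $\int\nabla Q\cdot\nabla\Phi\dd\mu=0$ for every test function $\Phi$. Moreover $Q\ge\frac12$ on the side of $\mathcal C$, $Q\ge-\frac12$ on its top, and $Q\ge0$ on $\{y=0\}$.

Suppose that $m>C_1M$, with $C_1$ so large that \eqref{eq:chain} gives $G>M$ on the top of $\mathcal C$. Then $G+2MQ\ge0$ on the top and on the side. The trace of $(G+2MQ)^-$ is bounded by that of $G^-$. By \eqref{eq:ideal}, $\Phi=(G+2MQ)^-\mathbf 1_{\mathcal C}$ is a test function, and testing with it yields $\Phi=0$. In particular,
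\[
G(x_0,y)\ge-2MQ(x_0,y)\ge0\qquad\text{for }0<y<y_0 .
\]
As $x_0$ was arbitrary, $G\ge0$ in $B_1(0)\times(0,y_0)$. Since $G>0$ on the top, $G>0$ in this cylinder. Because $0\in\Omega$, Harnack's inequality near the origin gives $G(0)>0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:linear}
Let $z\in\Omega$, and let $G,G_*$ be solutions in $\B_R^+(z)$ with $G_*\ge0$ and $G_*(z)>0$. Let $c=G(z)/G_*(z)$. Then, with $C=C(d,s)$,
\[
|c|\,G_*(X)\le CR\,\|G\|_{z,R},\qquad|G(X)-c\,G_*(X)|\le C\,|X-(z,0)|\,\|G\|_{z,R}\qquad\text{in }\B_{R/8}^+(z).
\]
\end{proposition}

\begin{proof}
Take $z=0$, $R=1$ and $\|G\|_{0,1}=1$. Changing the sign of $G$, we may assume $c\ge0$. The solution $Z=G-cG_*$ vanishes at the origin. By \eqref{eq:locbdd}, $Z\le|G|\le C$ in $\B_{1/2}^+$. Lemma \ref{lem:balance}(b), applied to $-Z$, gives $|Z|\le C$ in $\B_{1/8}^+$. This proves the first bound, and the second one for $|X|\ge1/64$.

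Let $M_\pm(r)=\sup_{\B_r^+}Z^\pm$ and $r\le1/64$. Lemma \ref{lem:balance}(b) gives $M_\pm(r)\le CM_\mp(4r)$. By \eqref{eq:locbdd} and Lemma \ref{lem:ACF},
\[
\sup_{\B_r^+}Z^2\le CM_+(4r)M_-(4r)\le Cr^2\,\|Z^+\|_{0,8r}\|Z^-\|_{0,8r}\le Cr^2\,\|Z\|_{0,1/8}^2\le Cr^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BHI}]
By \eqref{eq:CS}, $\E u_1$ and $\E u_2$ are solutions in $\B_R^+(z)$. We have $\E u_2>0$ for $y>0$, so $u_2(z)>0$ by Harnack's inequality. Also $\|\E u_1\|_{z,R}\le CR^{-1}\|u_1\|_{L^\infty}$. We conclude by Proposition \ref{prop:linear}.
\end{proof}

\subsection{Proof of the regularity of the quotient}

Let $Y=y^{2s}/(2sc_s)$. This function has zero trace. For $\ell=\ell(x)$ affine and any test function $\Phi$, integration by parts gives
\begin{equation}\label{eq:Y}
\int\nabla(\ell Y)\cdot\nabla\Phi\dd\mu=-\int_{\R^d}\ell(x)\Phi(x)\dd x .
\end{equation}
Consequently
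\[
W=\E w+Y
\]
is a nonnegative solution in every half-ball, and its trace is $w$. Harnack's inequality shows that $W(z,r)$ and $W(z',r')$ are comparable when $r$ and $r'$ are comparable and $|z-z'|\le Cr$. We will use the following further properties.

\begin{lemma}\label{lem:W}
Let $z\in\R^d$ and $r>0$. With constants depending only on $d$ and $s$:
\begin{itemize}
\item[(a)] $W(z,r)\ge cr^{2s}$, and $c\,r^{-2s}\,W(z,r)\,Y\le W\le CW(z,r)$ in $\B_{2r}^+(z)$;
\item[(b)] if $B_{2r}(z)\subset\Omega$, then $w\ge cW(z,r)$ in $B_r(z)$;
\item[(c)] $[\psi w]\le Cr^{N/2}\,W(z,r)\,\|\nabla\psi\|_{L^\infty}$ for Lipschitz $\psi$ vanishing outside $B_r(z)$;
\item[(d)] if $z\in\Omega$ and $G$ is a solution in $\B_r^+(z)$, then $|G(z)|/w(z)\le Cr^{1-2s}\|G\|_{z,r}$.
\end{itemize}
\end{lemma}

\begin{proof}
The first bound in (a) follows from $W\ge Y$, and the last one from Lemma \ref{lem:balance}(a) with $M=0$. The middle one holds because $y^{-2s}P_y(x-x')\ge cr^{-2s}P_r(z-x')$ for $(x,y)\in\B_{2r}^+(z)$ and all $x'$. Part (b) is Harnack's inequality. For (c), use \eqref{eq:CS}, \eqref{eq:cacc} with $\eta=\psi(x)(1-|y|/r)^+$, and (a). Part (d) follows from the first bound in Proposition \ref{prop:linear} with $G_*=W\ge Y$.
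\end{proof}

We treat the right-hand side by a Campanato-type decomposition. Fix $z\in\Omega$ and let $R_j=2^{-j}$. Put $\ell_0=0$. For $j\ge1$, let $\ell_j$ be the $L^2(B_{R_j}(z))$-projection of $f$ onto the affine functions. Define
\[
E_j(z)=R_j^{2s-1-d/2}\,\|f-\ell_j\|_{L^2(B_{R_j}(z))}\quad(j\ge0),\qquad E_{-1}(z)=E_0(z).
\]

\begin{lemma}\label{lem:decomp}
Let $f\in L^2_{\mathrm{loc}}(\R^d)$ and $z\in\Omega$. For each $j\ge0$, let $\Phi_j$ be the test function for $\B_{R_j}^+(z)$ such that
\[
\int\nabla\Phi_j\cdot\nabla\Phi\dd\mu=\int_{\R^d}(f-\ell_j)\Phi\dd x\qquad\text{for all test functions $\Phi$ for }\B_{R_j}^+(z).
\]
Then there are solutions $D_j$ in $\B_{R_j}^+(z)$ such that, for every $J\ge0$,
\begin{equation}\label{eq:decomp}
u=D_0+\dots+D_J+\Phi_J\qquad\text{in }B_{R_J}(z).
\end{equation}
Moreover, with $C=C(d,s)$,
\[
\|D_j\|_{z,R_j}\le CE_{j-1}(z),\qquad\|\Phi_j\|_{z,R_j}+R_j^{-N/2}\|\nabla\Phi_j\|_{L^2(\mu)}\le CE_j(z).
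\]
\end{lemma}

\begin{proof}
By \eqref{eq:CS} and Lemma \ref{lem:app1}(a), test functions for $\B_{R_j}^+(z)$ satisfy $\|\Phi(\cdot,0)\|_{L^2}\le CR_j^s\|\nabla\Phi\|_{L^2(\mu)}$. Poincar\'e's inequality in $x$ gives $\|\Phi\|_{L^2(\mu)}\le CR_j\|\nabla\Phi\|_{L^2(\mu)}$. Hence $\Phi_j$ exists and satisfies the stated bound, because $s-N/2=2s-1-d/2$.

By \eqref{eq:CS} and \eqref{eq:Y}, $G_j=\E u+\ell_jY-\Phi_j$ is a solution in $\B_{R_j}^+(z)$. Set $D_0=G_0$ and
\[
D_j=G_j-G_{j-1}=(\ell_j-\ell_{j-1})Y+\Phi_{j-1}-\Phi_j\qquad(j\ge1).
\]
Then \eqref{eq:decomp} holds, since $Y$ has zero trace. For $j\ge1$ we have $E_j\le CE_{j-1}$ and $R_j^{2s-1}|\ell_j-\ell_{j-1}|\le CE_{j-1}$ in $B_{R_j}(z)$, which gives the bound on $D_j$. For $j=0$ we use $\|\E u\|_{z,1}\le C\|u\|_{L^2}\le C\|f\|_{L^2(\Omega)}\le CE_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quotient}]
Normalize $\|f\|_{W^{\alpha,\infty}}=1$ and let $v=u/w$, so that $|v|\le1$. Both estimates are clear when $|x-z|\ge1/16$. Otherwise choose $J\ge0$ such that $R=R_J$ satisfies $R/32\le|x-z|<R/16$.

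We have $|f-\ell_j|\le CR_j^\alpha$ in $B_{R_j}(z)$. As $2s-1+\alpha>0$, it follows that $\sum_jE_j(z)\le C$. Let $Z_j=D_j-\frac{D_j(z)}{w(z)}W$. Proposition \ref{prop:linear} gives
\begin{equation}\label{eq:Zj}
\sum_{j=0}^J\ \sup_{\B_{R/8}^+(z)}|Z_j|\le CR .
\end{equation}

Next we bound $\Phi_J$. By Lemma \ref{lem:W}(a), the function $\Psi=C_1R^{2s}W/W(z,R)-Y$ is nonnegative in $\B_{2R}^+(z)$ for a suitable $C_1(d,s)$. By \eqref{eq:Y}, $\int\nabla\Psi\cdot\nabla\Phi\dd\mu=\int_{\R^d}\Phi\dd x$ for test functions $\Phi$. Let $M=\|f-\ell_J\|_{L^\infty(B_R(z))}$. Testing with $(\pm\Phi_J-M\Psi)^+$, restricted to $\B_R^+(z)$, gives $|\Phi_J|\le M\Psi$ there. Thus
\begin{equation}\label{eq:PhiJ}
\frac{|\Phi_J|}{w}\le\frac{CR^{2s+\alpha}}{W(z,R)}\qquad\text{in }\Omega\cap B_R(z).
\end{equation}

By \eqref{eq:decomp},
\begin{equation}\label{eq:diff}
v(x)-v(z)=\sum_{j=0}^J\frac{Z_j(x)}{w(x)}+\frac{\Phi_J(x)}{w(x)}-\frac{\Phi_J(z)}{w(z)} .
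\end{equation}
Multiply by $w(x)$ and use \eqref{eq:Zj}, \eqref{eq:PhiJ} and $w(x)\le CW(z,R)$. We get
\[
w(x)|v(x)-v(z)|\le CR+CR^{2s+\alpha}\le C|x-z|,
\]
which is \eqref{eq:main}.

Finally let $s<1/2$. Apply Lemma \ref{lem:W}(d) to each $Z_j$ in $\B_{R/16}^+(x)$. By \eqref{eq:Zj}, the sum in \eqref{eq:diff} is at most $CR^{1-2s}$ in absolute value. By \eqref{eq:PhiJ} and Lemma \ref{lem:W}(a), the other two terms are at most $CR^\alpha\le CR^{1-2s}$.
\end{proof}

\subsection{Proof of the convergence rates}

From now on $\Omega$ satisfies $(\mathrm A_\beta)$, and constants may depend on $\beta$, $\Lambda$ and $\sigma$. Away from $\Sigma$ we use the local form of \cite[Theorem 1.4]{AR}, in the following special case.

\begin{quote}
Suppose that $\Omega\cap B_1(0)$ is the region above a graph as in (ii). Let $g\in H^s(\R^d)\cap L^\infty(\R^d)$ vanish in $B_1(0)\setminus\Omega$ and solve $(-\Delta)^sg=F$ in $\Omega\cap B_1(0)$. Then, for a regularized distance $\delta$ that is comparable to $d_\Omega$ in $B_{1/2}(0)$ and independent of $g$,
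\begin{equation}\label{eq:AR}
\|g/\delta^s\|_{C^2(\overline\Omega\cap B_{1/2}(0))}\le C(d,s,\Lambda)\big(\|F\|_{C^2(B_1(0))}+\|g\|_{L^\infty(\R^d)}\big).
\end{equation}
\end{quote}

\begin{lemma}\label{lem:second}
Let $z\in\Omega$, let $G$ be a solution in $\B_R^+(z)$, and let $r=\kappa\min\{R,\rho(z)\}$ with $\kappa=2^{-10}\Lambda^{-1}$. Then there is $q\in C^2(B_r(z))$ such that $q=G/w$ in $\Omega\cap B_r(z)$ and
\[
W(z,r)\big(|\nabla q|+r|\nabla^2q|\big)\le C\,\|G\|_{z,R}\qquad\text{in }B_r(z).
\]
\end{lemma}

\begin{proof}
Subtracting a multiple of $W$ from $G$ changes $G/w$ by a constant. So by Proposition \ref{prop:linear} we may assume that $|G|\le Cr\|G\|_{z,R}$ in $\B_{128r}^+(z)$. Dilate so that $r=1/32$, and multiply $G$ and $W$ by constants so that $|G|\le1$ in $\B_4^+(z)$ and $W(z,r)=1$. Then $W\le C$ in $\B_4^+(z)$. We must bound $G/w$ in $C^2$.

If $d_\Omega(z)\ge2r$, the even reflections of $G$ and $W$ solve the equation in $\B_{2r}(z)$. So do their derivatives in $x$, which are therefore bounded in $\B_r(z)$. Also $w\ge c$ in $B_r(z)$ by Lemma \ref{lem:W}(b). The claim follows.

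Otherwise we place the origin at a boundary point with $|z|<1/16$. By the choice of $\kappa$, this point is not in $\Sigma$, and $\Omega\cap B_1(0)$ is the region above a graph as in (ii). Take $\chi\in C_c^\infty(\B_1(0))$ with $\chi=1$ in $\B_{1/2}(0)$, and let $g$ be the trace of $\chi G$. For $\phi\in C_c^\infty(\Omega\cap B_{1/4}(0))$, the function $\chi\E\phi$ is a test function. Hence \eqref{eq:CS} gives
\[
a(g,\phi)=\int\nabla(\chi G)\cdot\nabla\E\phi\dd\mu=\int\nabla\chi\cdot\big(G\nabla\E\phi-\E\phi\,\nabla G\big)\dd\mu=\int_{\R^d}F\phi\dd x',
\]
where
\[
F(x')=\int\nabla\chi\cdot\big(G\,\nabla_XP_y(x-x')-P_y(x-x')\nabla G\big)\dd\mu(X).
\]
For $X\in\operatorname{supp}\nabla\chi$ and $|x'|\le1/4$, both kernels and their derivatives in $x'$ are bounded by $Cy^{2s-1}$. This function belongs to $L^2(\B_1^+(0),\mu)$. By \eqref{eq:cacc}, $\|F\|_{C^2(B_{1/4}(0))}\le C$. The same argument applies to $W$. By \eqref{eq:AR}, rescaled, both $G/\delta^s$ and $w/\delta^s$ are bounded in $C^2(\overline\Omega\cap B_{1/8}(0))$.

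It remains to check Hopf's bound $w\ge c\,d_\Omega^s$ in $B_{1/8}(0)$. At points whose distance to the boundary is bounded below, $w\ge c$ by Lemma \ref{lem:W}(b). For $x$ close to the boundary, let $B'\subset\Omega$ be the ball of small fixed radius that is tangent to $\partial\Omega$ at the point nearest to $x$. Choose a smooth bump $0\le\phi\le w$ of fixed width and height, supported in $\Omega\cap B_{1/2}(0)$ and away from $B'$. Then $w-\phi\ge0$ in $\R^d$, and $(-\Delta)^s(w-\phi)\ge c$ in $B'$. Comparison with the torsion function of $B'$ gives $w(x)\ge c\,d_\Omega(x)^s$.

Thus $G/w$ is bounded in $C^2(\overline\Omega\cap B_{1/8}(0))$. Since $B_r(z)\subset B_{3/32}(0)$, a $C^2$ extension across the graph provides $q$.
\end{proof}

Assume $h\le1/48$ and fix $J$ with $48h\le R_J<96h$. For $z\in\Omega$ put
\[
\theta_j(z)=\frac h{h+\min\{R_j,\rho(z)\}},\qquad e(z)=\sum_{j=0}^J\theta_j(z)E_j(z).
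\]
Let $\zeta_z$ be a cutoff function on $\R^{d+1}$, equal to $1$ in $\B_{4h}(z)$ and to $0$ outside $\B_{5h}(z)$, with $|\nabla\zeta_z|\le1/h$.

\begin{lemma}\label{lem:local}
For each $z\in\Omega$ there is an affine function $p_z$, constant if $\kappa\rho(z)<6h$, such that
\[
[\zeta_z(u-p_zw)]\le Ch^{N/2}e(z).
\]
\end{lemma}

\begin{proof}
We approximate each term of \eqref{eq:decomp}. By \eqref{eq:CS} and Lemma \ref{lem:decomp}, $[\zeta_z\Phi_J]\le Ch^{N/2}E_J$, and $\theta_J\ge c$. For $0\le j\le J$ let $r_j=\kappa\min\{R_j,\rho(z)\}$.

If $r_j<6h$, then $\theta_j\ge c$, and we take the constant $\pi_j=D_j(z)/w(z)$. Proposition \ref{prop:linear} gives $|D_j-\pi_jW|\le ChE_{j-1}$ in $\B_{6h}^+(z)$. By \eqref{eq:CS} and \eqref{eq:cacc},
\[
[\zeta_z(D_j-\pi_jw)]\le Ch^{N/2}E_{j-1}\le Ch^{N/2}\theta_jE_{j-1}.
\]

If $r_j\ge6h$, let $q_j$ be given by Lemma \ref{lem:second} for $D_j$, and let $\pi_j$ be its first-order Taylor polynomial at $z$. Then $\zeta_z(D_j-\pi_jw)=\psi w$ on $\R^d$, where $\psi=\zeta_z(q_j-\pi_j)$ satisfies
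\[
\|\nabla\psi\|_{L^\infty}\le\frac{Ch\,E_{j-1}}{r_j\,W(z,r_j)} .
\]
By Lemma \ref{lem:W}(a), $W(z,5h)\le CW(z,r_j)$. So Lemma \ref{lem:W}(c) gives again $[\psi w]\le Ch^{N/2}\theta_jE_{j-1}$.

We take $p_z=\sum_j\pi_j$ and use $\theta_j\le2\theta_{j-1}$ for $j\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rates}]
By C\'ea's lemma, $[u-u_h]\le[u-wv_h]$ for every $v_h\in\PL$. If $h>1/48$, we take $v_h=0$. Otherwise we proceed in three steps.

\medskip
\emph{Step 1: the competitor.} For each vertex choose $z_i\in\Omega$ with $|z_i-x_i|\le h$. Write $p_i=p_{z_i}$ and $e_i=e(z_i)$, and set
\begin{equation}\label{eq:competitor}
v_h=\sum_ip_i(x_i)\,\varphi_i .
\end{equation}
In $\Omega$ we have $\sum_k\varphi_k=1$ and $p_k=\sum_ip_k(x_i)\varphi_i$. Therefore
\begin{equation}\label{eq:split}
u-wv_h=\sum_k\varphi_k(u-p_kw)+\sum_{k,i}(p_k-p_i)(x_i)\,\varphi_k\varphi_i\,w .
\end{equation}
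Since $\varphi_k=\varphi_k\zeta_{z_k}$, Lemmas \ref{lem:local} and \ref{lem:app1}(b) give $[\varphi_k(u-p_kw)]\le Ch^{N/2}e_k$. We claim that
\begin{equation}\label{eq:jump}
|(p_k-p_i)(x_i)|\,[\varphi_k\varphi_iw]\le Ch^{N/2}(e_i+e_k).
\end{equation}
We may assume $\varphi_k\varphi_i\not\equiv0$, so that $|z_i-z_k|\le3h$. Write
\begin{equation}\label{eq:pdiff}
(p_k-p_i)w=(u-p_iw)-(u-p_kw).
\end{equation}
If $p_i$ and $p_k$ are both constant, we multiply by $\varphi_k\varphi_i$ and obtain \eqref{eq:jump} from the same two lemmas.

Otherwise $\kappa\rho(z)\ge6h$ for some $z\in\{z_i,z_k\}$. By (ii), $B_h(z)$ contains a ball $B$ of radius $ch$ whose double lies in $\Omega$. By Lemma \ref{lem:W}(b), $w\ge cW(z,h)$ in $B$. Both $\zeta_{z_i}$ and $\zeta_{z_k}$ equal $1$ in $B$. Using that $p_k-p_i$ is affine, then \eqref{eq:pdiff} and Lemmas \ref{lem:app1}(a) and \ref{lem:local}, we find
\[
h^{d/2}\,W(z,h)\,|(p_k-p_i)(x_i)|\le C\|(p_k-p_i)w\|_{L^2(B)}\le Ch^{s+N/2}(e_i+e_k).
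\]
Here $s+N/2-d/2=1$. Lemma \ref{lem:W}(c) gives $[\varphi_k\varphi_iw]\le Ch^{N/2-1}W(z,h)$, and \eqref{eq:jump} follows.

The terms in \eqref{eq:split} have supports with bounded overlap. By Lemma \ref{lem:app1}(c) and Minkowski's inequality,
\begin{equation}\label{eq:sum}
[u-wv_h]\le Ch^{1-s}\Big(h^d\sum_ie_i^2\Big)^{1/2}\le Ch^{1-s}\sum_{j=0}^J\Big(h^d\sum_i\theta_j(z_i)^2E_j(z_i)^2\Big)^{1/2}.
\end{equation}

\emph{Step 2: summation.} Fix $j$ and write $R=R_j$. Tile $\R^d$ by cubes $Q$ of diameter $R$, and let $Q^*$ be the ball of radius $2R$ concentric with $Q$. The function $\theta_j$, defined on $\R^d$ by the same formula, is comparable to $\theta_j(z_i)$ in $B_h(z_i)$. These balls have bounded overlap. Splitting according to the dyadic size of $\rho$ and using (i),
\[
h^d\sum_{z_i\in Q}\theta_j(z_i)^2\le C\int_{Q^*}\theta_j^2\dd x\le CR^d\sum_{\substack{r\text{ dyadic}\\ h\le r\le R}}\Big(\frac hr\Big)^2\Big(\frac rR\Big)^\beta\le CR^d\Big(\frac hR\Big)^\beta L_{h/R}^2 .
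\]
For $z\in Q$ we have $B_R(z)\subset Q^*$. Hence
\[
\sum_Q\ \sup_{z\in Q\cap\Omega}E_j(z)^2\le CR^{4s-2-d+2t}\,\|f\|_{H^t}^2 .
\]
This follows from Lemma \ref{lem:app2} if $j\ge1$, and is immediate if $j=0$. Inserting both bounds in \eqref{eq:sum},
\[
[u-u_h]\le C\,h^{t+s}\,\|f\|_{H^t}\sum_{j=0}^J\Big(\frac{R_j}h\Big)^{t-t_*}L_{h/R_j}.
\]
The sum is bounded if $t<t_*$. It is at most $CL_h\lvert\log h\rvert$ if $t=t_*$, and at most $Ch^{t_*-t}L_h$ if $t>t_*$. This proves the estimate in the energy norm.

\medskip
\emph{Step 3: duality.} Let $\phi\in V$ solve \eqref{eq:problem} with right-hand side $u-u_h$, and let $\phi_h\in V_h$ be its Galerkin approximation. By Galerkin orthogonality and the case $t=0$,
\[
\|u-u_h\|_{L^2}^2=a(u-u_h,\phi-\phi_h)\le C\varepsilon_0(h)\,[u-u_h]\,\|u-u_h\|_{L^2}.\qedhere
\]
\end{proof}

Corollary \ref{cor:rates} follows, since $t_*$ equals $1-2s$, $\frac32-2s$ and $2-2s$ for $\beta=0$, $1$ and $2$.

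\section{Extensions and open problems}\label{sec:open}

\paragraph{Computing the weight.}
The torsion function must be computed once for each domain, and an accuracy that is polynomial in $h$ is enough. Indeed, $E_j\le R_j^{2s-1-d/2}\|f\|_{L^2}$. Lemmas \ref{lem:W}(a), \ref{lem:W}(d) and \ref{lem:second} then show that the competitor \eqref{eq:competitor} satisfies $\|v_h\|_{L^\infty}\le Ch^{-1-d/2}\|f\|_{L^2}$. By Lemma \ref{lem:app1}(b), for any $\widetilde w\in V$,
\[
[v_h(w-\widetilde w)]\le Ch^{-2-d/2}\,\|f\|_{L^2}\,[w-\widetilde w].
\]
Therefore Theorem \ref{thm:rates} holds for the space $\widetilde w\,\PL$ whenever $[w-\widetilde w]\le h^{4+d/2}$. In a polygon, the $hp$-method of \cite{FMMS} has error $O(\exp(-bn^{1/4}))$ with $n$ unknowns. It thus provides such a $\widetilde w$ with $O(\lvert\log h\rvert^4)$ unknowns. We have not analysed quadrature or conditioning, and we report no numerical experiments.

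\paragraph{Sharp rates in rough sets.}
For $s>1/2$, Section \ref{sec:example} shows that the order $3/2-s$ cannot be improved under $(\mathrm A_1)$. We do not know the best order valid in all Lipschitz domains, nor whether $1-s$ is the best order valid in all open sets. We expect that the logarithm can be removed in a fixed Lipschitz polytope.

\paragraph{The best H\"older exponent.}
For $s<1/2$, Theorem \ref{thm:quotient} gives $u/w\in C^{0,1-2s}$ in every bounded open set. Its proof combines the worst case for the numerator with the worst case for the denominator, so this exponent need not be optimal.

\paragraph{Generalised fractional Laplacians.}
Our argument uses the extension in an essential way. It would be interesting to know whether \eqref{eq:main} holds for stable operators with a smooth anisotropic kernel.

\section{An explicit example}\label{sec:example}

\begin{proposition}
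Let $d=1$, $s\in(1/2,1)$, $I=(-\frac12,\frac12)$ and $\Omega=I\setminus\{0\}$, which satisfies $(\mathrm A_1)$. Let $f\in C_c^\infty(\R)$ with $f(x)=x$ in $I$. Then $w\,(u/w)'$ has a nonzero limit at the boundary point $0$. Moreover, for the mesh with vertices in $h\mathbb Z$ and $h$ small,
\[
[u-u_h]\ge c\,h^{3/2-s}.
\]
\end{proposition}

\begin{proof}
Here $V$ consists of the functions in the energy space of $I$ that vanish at $0$. The solution of the problem in $I$ is a positive multiple of $x(\frac14-x^2)_+^s$ \cite{Dy}. It lies in $V$, so it equals $u$. Thus $u$ is smooth near $0$, with $u(0)=0$ and $u'(0)>0$.

The function $w$ is even and solves $(-\Delta)^sw=1-\lambda\delta_0$ in $I$, where $\delta_0$ is the Dirac mass. We have $\lambda\ne0$, because the torsion function of $I$ does not vanish at $0$. The fundamental solution is a nonzero multiple of $|x|^{2s-1}$. By interior regularity, $w=b|x|^{2s-1}+g$ near $0$, where $b\ne0$ and $g$ is smooth and even with $g(0)=0$. Hence
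\[
w\,(u/w)'=u'-uw'/w\longrightarrow(2-2s)\,u'(0)\ne0\qquad\text{as }x\to0 .
\]

On $(0,h)$, the function $u_h$ belongs to the span of $w$ and $xw$. Rescaling to $(0,1)$,
\[
\liminf_{h\to0}h^{-3/2}\|u-u_h\|_{L^2(0,h)}\ge\dist_{L^2(0,1)}\big(u'(0)\,x,\ \operatorname{span}\{x^{2s-1},x^{2s}\}\big)>0 .
\]
On the other hand, $u-u_h$ vanishes at $0$, so Morrey's inequality gives $|(u-u_h)(x)|\le C|x|^{s-1/2}[u-u_h]$. Therefore $\|u-u_h\|_{L^2(0,h)}\le Ch^s[u-u_h]$, and the lower bound follows.
\end{proof}

\appendix
\section{Functional inequalities}

\begin{lemma}\label{lem:app1}
Let $v\in H^s(\R^d)$ vanish outside a ball of radius $r$. Then, with $C=C(d,s)$:
\begin{itemize}
\item[(a)] $\|v\|_{L^2}\le Cr^s[v]$;
\item[(b)] $[\varphi v]\le C\big(\|\varphi\|_{L^\infty}+r\|\nabla\varphi\|_{L^\infty}\big)[v]$ for all $\varphi\in W^{1,\infty}(\R^d)$.
\end{itemize}
Moreover, for any finite family $v_i\in H^s(\R^d)$:
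\begin{itemize}
\item[(c)] if at most $M$ of the $v_i$ are nonzero at each point, then $[\sum_iv_i]^2\le2M\sum_i[v_i]^2$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), restrict the double integral defining $[v]^2$ to $x$ in the ball and $|x-x'|>2r$.

For (b), let $K=\|\varphi\|_{L^\infty}+r\|\nabla\varphi\|_{L^\infty}$. Then
\[
|(\varphi v)(x)-(\varphi v)(x')|\le K|v(x)-v(x')|+2K\min\{1,|x-x'|/r\}\,|v(x)| .
\]
Hence $[\varphi v]\le CK([v]+r^{-s}\|v\|_{L^2})$, and we use (a).

For (c), at most $2M$ of the differences $v_i(x)-v_i(x')$ are nonzero for each pair $(x,x')$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:app2}
Let $t\in[0,2]$, and let $\mathcal F$ be a family of balls of radius $r$ with overlap at most $M$. Then
\[
\sum_{B\in\mathcal F}\ \inf_{\ell\text{ affine}}\|f-\ell\|_{L^2(B)}^2\le C(d,t,M)\,r^{2t}\,\|f\|_{H^t(\R^d)}^2 .
\]
\end{lemma}

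\begin{proof}
Let $\Pi_B$ be the $L^2(B)$-projection onto the affine functions. Consider the linear map $f\mapsto(f-\Pi_Bf)_{B\in\mathcal F}$, with values in $\bigoplus_BL^2(B)$. Its norm on $L^2(\R^d)$ is at most $M^{1/2}$. By the Bramble--Hilbert lemma, its norm on $H^2(\R^d)$ is at most $Cr^2$. Interpolation gives the result.
\end{proof}

\end{document}
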